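\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\tail}{\mathrm{tail}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
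\numberwithin{equation}{section}

\title[Non-Uniqueness at Gibbs Equilibrium]{Non-Uniqueness at Gibbs Equilibrium for Generalised 2D Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{energy-enstrophy measure, modified SQG equations, Liouville operator, non-uniqueness}

\begin{document}

\begin{abstract}
We consider the generalised Euler (modified SQG) equations on the 2-dimensional torus, with velocity $\nabla^\perp(-\Delta)^{-(1+\epsilon)/2}\omega$ and with neither forcing nor viscosity, in equilibrium under their energy-enstrophy Gaussian measures. We prove that for small $\epsilon>0$, at every temperature, the dynamics is not unique. The Liouville operator has infinite deficiency indices. Stationary solutions with Gibbsian marginals are not unique in law, and they can branch instantly from almost every initial datum. The same holds for every $\epsilon\in(0,1)$ after an anisotropic perturbation of the kernel of arbitrarily small amplitude. The Euler case $\epsilon=1$ is not covered. The proof is an iteration in Wiener chaos which moves the error in the Liouville equation to infinite frequency.
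\end{abstract}

\maketitle

\section{Introduction}

Grotto and Romito \cite{GR} proved that the fluctuations of Onsager's point vortex ensembles converge to Kraichnan's energy-enstrophy Gaussian measures. Their theorem describes the fluctuation field at one instant. The evolution of that field should be given by the fluid equation itself, started from the Gaussian measure, and one would like to know whether this description determines it. We study the question for the family
\begin{equation}\label{eq}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-(1+\epsilon)/2}\omega,\qquad 0<\epsilon\le1,
\end{equation}
which goes from the surface quasi-geostrophic (SQG) equation, $\epsilon=0$, to the Euler equations, $\epsilon=1$. These equations are Hamiltonian and formally preserve the energy-enstrophy measures. For $\epsilon>0$ the nonlinearity is a square integrable random variable under these measures.

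The static theory is by now well developed. A Central Limit Theorem for regularised generalised vortices is in \cite{GeR}, and we refer to \cite{G26,DRG} for recent work at negative temperature. On the dynamical side, stationary solutions with Gaussian marginals were constructed for $\epsilon=1$ by Albeverio and Cruzeiro \cite{AC}, and as limits of point vortices by Flandoli \cite{Fl}. For $0<\epsilon<1$ the corresponding results are due to Nahmod, Pavlovi\'c, Staffilani and Totz \cite{NPST} and to Flandoli and Saal \cite{FS}.

All these constructions rest on compactness. They do not say whether the solution is unique in law, or whether it is a function of its initial datum. The linear version of the problem goes back to \cite{ARH}: it asks whether the Liouville operator is essentially self-adjoint on cylinder functions, see \cite{AF,DFR}. The answer is positive for finitely many vortices \cite{G20}. For the Gaussian measures the uniqueness theory of \cite{AFi} does not apply, since the vector field does not take values in the Cameron--Martin space. To our knowledge, these questions have not been decided for any $\epsilon\in(0,1]$.

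Our main result, Theorem~\ref{thm:main}, answers all three in the negative when $\epsilon$ is small. It also shows that the Liouville equation has a bounded solution which starts at equilibrium and leaves it, and that a stationary solution need not conserve energy. Theorem~\ref{thm:aniso} extends these conclusions to the whole range $0<\epsilon<1$, if the symbol of the kernel is changed by an arbitrarily small relative amount. We do not reach the Euler equations; the obstruction is described in Section~\ref{sec:remarks}.

Non-uniqueness of weak solutions is known in many settings, for instance \cite{BSV,HQSZ}, and \cite{HZZ} with rough random forcing. In those works the solutions are not required to follow a Gibbs measure. Here the law at every time is prescribed, so no large perturbation can be added to the field. We perturb probability densities instead. The scheme is inspired by the convex integration for linear transport equations of Modena and Sz\'ekelyhidi \cite{MS}, but the vector field is fixed and only the density is constructed. The use of the superposition principle to turn positive densities into non-unique trajectories comes from \cite{BCD}. For the Fock space calculus we follow \cite{AF,GP}.

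\subsection{General Outline and Notation}

Section~\ref{sec:iso} treats \eqref{eq}. An octave of frequencies near $K\gg|k|$ exerts on the mode $k$ a random force of size $|k|^2K^{-\epsilon}$. When $\epsilon$ is small, about $1/\epsilon$ octaves contribute comparably, and together they are much stronger than the interaction of $k$ with its neighbours. We exploit this in three steps:
\begin{itemize}
\item an error in the Liouville equation is cancelled by a small correlation between the low modes and many high octaves, at the price of a new error at higher frequency;
\item the new error is smaller than the old one in $L^r$, for one very large $r$, so the iteration produces eigenfunctions of the adjoint Liouville operator;
\item since $r$ is large, the eigenfunctions can be truncated to bounded densities with a small source, and these are carried by exact trajectories.
\end{itemize}
Section~\ref{sec:aniso} adapts the second step to anisotropic kernels, and Section~\ref{sec:remarks} contains concluding remarks.

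We write $\T^2=\R^2/(2\pi\Z)^2$, $\Z^2_0=\Z^2\setminus\{0\}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $p\times q=p_1q_2-p_2q_1$. All frequencies belong to $\Z^2_0$. Unless stated otherwise, $C$ and $c$ are positive absolute constants. For an $\ell^2$-valued random variable $J$, $|J|$ is its $\ell^2$ norm and $\norm{J}_r=\EE[|J|^r]^{1/r}$.

\section{The Isotropic Case}\label{sec:iso}

\subsection{Gibbsian Solutions and the Liouville Operator}

Let $m(k)=|k|^{-1-\epsilon}$, fix an inverse temperature $\beta>-1$, and put $w_k=(1+\beta m(k))^{-1}$. The \emph{energy-enstrophy measure} $\mu$ is the law of
\[
\omega=\sum_{k}\sqrt{w_k}\,\xi_k\,e^{ik\cdot x},
\]
where the $\xi_k$ are standard complex Gaussians, independent except for $\xi_{-k}=\bar\xi_k$. The case $\beta=0$ is white noise. The parameter conjugate to enstrophy has been set to $1$ by rescaling $\omega$ and time. The renormalised energy is
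\[
\cE=\tfrac12\sum_k m(k)w_k\big(|\xi_k|^2-1\big)\in L^2(\mu).
\]
In the coordinates $\xi_k$, equation \eqref{eq} reads $\dot\xi_k=B_k$, where
\begin{equation}\label{Bk}
B_k=\sum_{p+q=k}b(p,q)\xi_p\xi_q,\qquad
b(p,q)=\tfrac12(p\times q)\big(m(p)-m(q)\big)\sqrt{\frac{w_pw_q}{w_{p+q}}}.
\end{equation}
The series converges in $L^2(\mu)$ by \eqref{total} below, and we fix a Borel version of its sum.

\begin{defi}
A \emph{Gibbsian solution} on a time interval is a process $(\omega_t)$ such that $\omega_t$ has law $\mu$ for every $t$, and almost surely each coordinate $t\mapsto\xi_{t,k}$ is absolutely continuous with derivative $B_k(\omega_t)$.
\end{defi}

For $\beta=0$ these are the white noise solutions of \cite{Fl,FS}. Their paths are continuous in $H^{s}(\T^2)$ for all $s<-1$, by Kolmogorov's criterion.

Let $\cC$ be the space of smooth functions of finitely many modes which are bounded together with their derivatives. The \emph{Liouville operator} is
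\[
\cL G=\sum_kB_k\,\partial_kG,\qquad \partial_k=\partial/\partial\xi_k,\qquad G\in\cC.
\]
It is real and antisymmetric in $L^2(\mu)$. We say that $\rho_t$ solves the \emph{Liouville equation} with source $s_t$ if
\begin{equation}\label{liouville}
\frac{d}{dt}\EE[\rho_tG]=\EE[\rho_t\,\cL G]+\EE[s_tG],\qquad G\in\cC,
\end{equation}
holds in integrated form. If no source is mentioned, then $s=0$.

\begin{thm}\label{thm:main}
There is $\epsilon_0>0$ such that, for all $\epsilon\in(0,\epsilon_0]$ and all $\beta>-1$, the following hold.
\begin{enumerate}
\item For every $\lambda\in\C$, the space of $F\in L^2(\mu)$ with
\begin{equation}\label{eigen}
\EE[F\,\cL G]=\lambda\,\EE[FG],\qquad G\in\cC,
\end{equation}
is infinite dimensional. Hence $(i\cL,\cC)$ has infinite deficiency indices, and is not essentially self-adjoint.
\item For every $T>0$ there are two stationary Gibbsian solutions whose correlation functions $t\mapsto\EE[\xi_{t,k}\bar\xi_{0,k}]$ differ on $[0,T]$ for some $k$.
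\item There is a stationary Gibbsian solution such that, for $\mu$-almost every $\omega_0$ and every $T>0$, the conditional law of $(\omega_t)_{0\le t\le T}$ given $\omega_0$ is not a Dirac mass.
\item The Liouville equation has a solution with $0\le\rho_t\le2$ and $\rho_0=1$ which is not constant in time.
\item There is a stationary Gibbsian solution along which $\cE$ is not conserved.
\end{enumerate}
\end{thm}

The core of the proof is the following construction. The relation between $r$ and $\Lambda$ in it is what will allow us to truncate.

\begin{prop}\label{prop:eigen}
There is $\epsilon_0>0$ such that for all $\epsilon\in(0,\epsilon_0]$ and $\beta>-1$ there are constants $D$ and $\Lambda\ge2^{10}$ with the following property. Put $r=4\log_2\Lambda$. Let $|k_0|\ge D$, let $\lambda\in\C$ with $|\lambda|\le|k_0|^{2-\epsilon}$, and let $F_0$ be either $\xi_{k_0}$ or $|\xi_{k_0}|^2-1$. Then there are polynomials $F_n$, $n\ge1$, of degree at most $4n+2$ in the modes $|k|\le D\Lambda^n|k_0|$, such that
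\[
\norm{F_n}_r\le D\,4^{-n}\qquad(n\ge0)
\]
and $F=\sum_{n\ge0}F_n$ satisfies \eqref{eigen}. Moreover, $F-F_0$ is orthogonal to $\cE$ and to all $L^2$ functions of the modes $|k|\le|k_0|$.
\end{prop}

\subsection{Triads and Wiener Chaos}

A \emph{triad} is a pair $(p,q)$ with $p,q,p+q\in\Z^2_0$. We call $p,q$ its \emph{children}, $k=p+q$ its \emph{parent}, and all three its \emph{legs}. For a set $\cT$ of triads let
\[
\sigma(\cT)^2=\sup_k\sum_{(p,q)\in\cT,\ p+q=k}b(p,q)^2 .
\]

\begin{lem}\label{lem:coef}
Let $0<\epsilon\le\frac12$. There is $\kappa=\kappa(\beta)$ such that:
\begin{enumerate}
\item[(a)] if $|q|\le|p|$ and all legs have length at least $\kappa$, then $|b(p,q)|\le C|p+q|^2|p|^{-1}|q|^{-\epsilon}$;
\item[(b)] if $\kappa\le h\le H$, and each triad in $\cT$ has all legs of length at most $H$ and one of length at most $h$, then $\sigma(\cT)\le CHh^{1-\epsilon}$;
\item[(c)] if $\kappa\le h\le K/2$, and each triad in $\cT$ has parent of length at most $h$ and longer child of length in $(K,H]$, then $\sigma(\cT)^2\le Ch^4K^{-2\epsilon}\log(2H/K)$.
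\end{enumerate}
Moreover, for all $k$,
\begin{equation}\label{total}
\sum_{p+q=k}b(p,q)^2\le C_{\beta,\epsilon}|k|^{4-2\epsilon}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\beta=0$, and let $|q|\le|p|$ and $k=p+q$. If $|k|\ge|p|/2$, use $|p\times q|\le|p||q|$ and $|m(p)-m(q)|\le m(q)$. Otherwise use $|p\times q|\le|p||k|$ and the mean value theorem between $p$ and $-q$. This proves (a) for all triads. Since $|p|\ge\max(|q|,|k|/2)$, summing over $q$ gives (c) and \eqref{total}. In (b), the triads with $|q|\le h$ contribute at most $CH^2h^{2-2\epsilon}$ to $\sigma^2$. The others have $|k|\le h$ and contribute at most $Ch^{4-2\epsilon}\log(2H/h)$, which obeys the same bound.

For general $\beta$, choose $\kappa_0$ such that $w_k\in[\frac12,2]$ when $|k|\ge\kappa_0$. If all legs have length at least $\kappa_0$, the square root in \eqref{Bk} lies in $[\frac13,3]$. For the remaining triads it is at most $C_\beta$. By the case $\beta=0$ with $h=\kappa_0$, these triads contribute to $\sigma^2$ at most $C_\beta H^2$ in (b), and $C_\beta K^{-2\epsilon}\log(2H/K)$ in (c). Both terms are absorbed if $\kappa\ge\kappa_0$ is large.
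\end{proof}

Let $a_k=\partial_k$, and let $a_k^*=\xi_k-\partial_{-k}$ be its adjoint. On Wick monomials, $a_k$ removes a factor $\xi_k$ and $a_k^*$ adds one. Define
\[
A_\cT=\sum_{(p,q)\in\cT}b(p,q)\,a_p^*a_q^*a_{p+q}.
\]
Thus $A_\cT$ replaces a parent by its two children, and $A_\cT^*$ does the opposite. The coefficient $b$ is symmetric and even, and \eqref{Bk} gives
\[
b(p,q)+b(q,\ell)+b(\ell,p)=0\qquad\text{if }p+q+\ell=0 .
\]
Let $\cT(K)$ be the set of triads with all legs of length at most $K$. Insert $\xi_p=a_p^*+a_{-p}$ in the Galerkin truncation of $\cL$. By the last identity, the terms with three annihilation operators cancel, and those with two add up to $-A^*_{\cT(K)}$. Hence
\begin{equation}\label{galerkin}
\sum_{(p,q)\in\cT(K)}b(p,q)\,\xi_p\xi_q\,\partial_{p+q}=A_{\cT(K)}-A_{\cT(K)}^* .
\end{equation}
Write $\cF(K)$ for the $\sigma$-algebra of the modes $|k|\le K$. If $G$ depends only on those modes, the operator \eqref{galerkin} maps it to $\EE[\cL G\,|\,\cF(K)]$.

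\begin{lem}\label{lem:gauss}
Let $K\ge0$, $r\ge8$, $d\ge1$, and let $P$ be a polynomial whose degree in the modes $|k|>K$ is at most $d$.
\begin{enumerate}
\item[(a)] $\norm{P}_r\le r^{d/2}\norm{\EE[|P|^2\,|\,\cF(K)]^{1/2}}_r$. This also holds if $P$ is $\ell^2$-valued.
\item[(b)] If all legs of all triads in $\cT$ are longer than $K$, then
\[
\norm{A_\cT P}_r+\norm{A_\cT^*P}_r\le r^{2d}\sigma(\cT)\norm{P}_r .
\]
\item[(c)] If $\EE[P\,|\,\cF(K)]=0$, then $P=\sum_{|k|>K}a_k^*I_k$ with $\norm{I}_r\le r^{d/2}\norm{P}_r$. Here $I_k=a_k\cN^{-1}P$ and $\cN=\sum_{|k|>K}a_k^*a_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $\cF(K)$. Then (a) is Gaussian hypercontractivity \cite[Chapter 5]{Jan}. On the $j$-th chaos, $A_\cT$ maps a symmetric kernel $f$ to the symmetrisation of $j\,b(p,q)1_\cT(p,q)f(p+q,k_2,\dots,k_j)$. Its $L^2$ norm there is at most $j\sqrt{j+1}\,\sigma(\cT)$. So both operators in (b) have conditional $L^2$ norm at most $(d+1)^{3/2}\sigma(\cT)$ on polynomials of degree $d$. Now apply (a) with degree $d+1$, and Jensen's inequality. In (c) we have
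\[
\EE[|I|^2\,|\,\cF(K)]=\EE[\bar P\,\cN^{-1}P\,|\,\cF(K)]\le\EE[|P|^2\,|\,\cF(K)],
\]
and we apply (a) again.
\end{proof}

\subsection{Moving the Error to Higher Frequencies}\label{ssec:scheme}

We now define the $F_n$. The scheme has two parameters, $R\ge8$ and $\Lambda\ge\max(4R^2,2^{10})$, and we put $r=4\log_2\Lambda$. Let
\[
K_{-1}=0,\qquad K_n=R\Lambda^n|k_0|\quad(n\ge0),\qquad \cF_n=\cF(K_n),
\]
and let $\cL_n$ be the operator \eqref{galerkin} with $K=K_n$. The errors will live on the shells $\cA_n$, and the corrections on the bands $\cB_n$:
\[
\cA_n=\{K_n/\Lambda<|k|\le K_n\},\qquad \cB_n=\{K_n/R^2\le|p|\le K_n/R\}.
\]
For $n\ge1$ and $k\in\cA_{n-1}$, the force exerted by $\cB_n$ on the mode $k$ and its variance are
\[
Q_{n,k}=\sum_{p,q\in\cB_n,\ p+q=k}b(p,q)\xi_p\xi_q,\qquad v_{n,k}=\EE|Q_{n,k}|^2=2\sum_{p,q\in\cB_n,\ p+q=k}b(p,q)^2 .
\]
For distinct $k$ the $Q_{n,k}$ are orthogonal, and they are independent of $\cF_{n-1}$. We shall see that $v_{n,k}>0$.

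We construct polynomials $F_n$ and $I_{n,k}$ in the modes $|k|\le K_n$ such that
\begin{equation}\label{error}
S_n:=(\lambda+\cL_n)(F_0+\dots+F_n)=\sum_{k\in\cA_n}a_k^*I_{n,k}.
\end{equation}
Every Wick monomial of $S_0$ contains a mode of length at least $|k_0|/2$. So Lemma~\ref{lem:gauss}(c) with $K=|k_0|/3$ provides $I_0$. Given $I_{n-1}$, set
\begin{equation}\label{Fn}
F_n=\sum_{k\in\cA_{n-1}}\frac{I_{n-1,k}}{v_{n,k}}\,Q_{n,k}.
\end{equation}
Each $F_n$, including $F_0$, depends only on the modes $|k|\le K_n/R$. For $n\ge1$, $F_n$ is orthogonal to $L^2(\cF_{n-1})$. It is also orthogonal to $\cE$, because the two band modes in each of its monomials have non-zero sum. By Lemma~\ref{lem:gauss}(a),
\begin{equation}\label{Fnorm}
\norm{F_n}_r\le r\,\Big\|\Big(\sum_k|I_{n-1,k}|^2/v_{n,k}\Big)^{1/2}\Big\|_r .
\end{equation}

The choice \eqref{Fn} cancels the previous error. Indeed, let $G$ be a polynomial in the modes $|k|\le K_{n-1}$. The only part of $\cL_nG$ that is not orthogonal to $F_n$ is $\sum_{k\in\cA_{n-1}}Q_{n,k}\,a_kG$. Therefore
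\[
\EE[\bar G\,\cL_nF_n]=-\EE[\overline{\cL_nG}\,F_n]=-\sum_k\EE[\overline{a_kG}\,I_{n-1,k}]=-\EE[\bar G\,S_{n-1}],
\]
that is,
\begin{equation}\label{cancel}
\EE[\cL_nF_n\,|\,\cF_{n-1}]=-S_{n-1}.
\end{equation}

To describe the new error, split $\cT(K_n)$ into the sets $\cT^j$, $0\le j\le n$, of triads whose shortest leg has length in $(K_{j-1},K_j]$. Each monomial of $F_n$ has exactly two modes above $K_{n-1}$, and their sum has length at most $K_{n-1}$. Hence $A^*_{\cT^n}F_n=0$. Put $Y=\sum_{j<n}(A_{\cT^j}-A^*_{\cT^j})F_n$. By \eqref{cancel}, $S_n=S^\loc+S^\low+S^\tail$, where
\begin{gather*}
S^\loc=A_{\cT^n}F_n,\qquad S^\low=Y-\EE[Y\,|\,\cF_{n-1}]+\lambda F_n,\\
S^\tail=(\cL_n-\cL_{n-1})\sum_{i<n}F_i .
\end{gather*}

A triad acting on $F_n$ either leaves one of the two band modes in place, or merges them into a mode of length at most $K_{n-1}$. The terms of the second kind are those removed by the conditional expectation in $S^\low$. So every Wick monomial of $S^\loc$ and of $S^\low$ contains a mode of $\cB_n$. Their degree in the modes above $K_{n-1}$ is at most $4$.

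In $S^\tail$, each $F_i$ depends only on modes of length at most $K_{n-1}/R$. So the only terms that survive replace such a mode by two children, the longer of which is in $\cA_n$.

We may therefore apply Lemma~\ref{lem:gauss}(c) to $S^\low$ with $K=K_n/(2R^2)$, and to $S^\tail$ with $K=K_{n-1}$. This gives vectors $I^\low$ and $I^\tail$, indexed by modes longer than those values of $K$, with
\begin{equation}\label{currents}
\|I^\low\|_r\le r^2\|S^\low\|_r,\qquad \|I^\tail\|_r\le r\|S^\tail\|_r .
\end{equation}
The term $S^\loc$ can be treated like $S^\low$, but in this section we use the explicit choice \eqref{Jloc} below. In either case $I_n=I^\loc+I^\low+I^\tail$ satisfies \eqref{error}, and
\begin{equation}\label{Szero}
\EE[S_n\,|\,\cF_{n-1}]=0 .
\end{equation}

We also need to follow the degrees. Let $d_j$ be the degree in the modes above $K_j$. Formula \eqref{Fn} raises $d_j$ by at most $2$, and so does the action of a triad. Passing from $S_n$ to $I_n$ does not raise it. By induction on $n$,
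\begin{equation}\label{degree}
d_j(F_n)\le4(n-j)-2,\qquad d_j(I_n)\le4(n-j),\qquad -1\le j<n .
\end{equation}
Thus, although the total degree grows with $n$, few factors lie near the top scale. Lemma~\ref{lem:gauss}(b) with $K=K_{j-1}$ turns this into the following bound: if $0\le j\le i$ and all legs of $\cT$ are longer than $K_{j-1}$, then
\begin{equation}\label{multi}
\norm{A_\cT F_i}_r+\norm{A_\cT^*F_i}_r\le r^{8(i-j+1)}\sigma(\cT)\norm{F_i}_r .
\end{equation}
Lemma~\ref{lem:coef}(b) gives $\sigma(\cT^j)\le CK_nK_j^{1-\epsilon}$. Also $|\lambda|\le\Lambda^{-1}K_n^{2-\epsilon}$. Summing \eqref{multi} over $j<n$, we obtain
\begin{equation}\label{low}
\|S^\low\|_r\le Cr^{16}\Lambda^{-(1-\epsilon)}K_n^{2-\epsilon}\norm{F_n}_r\qquad\text{provided }2r^8\le\Lambda^{1-\epsilon}.
\end{equation}

\subsection{Controlling the Iteration}

Let $M$ be a large absolute constant, fixed at the end, and choose
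\[
R=2^M,\qquad\Lambda=R^5,\qquad r=20M,\qquad \epsilon_0=\frac1{5M}.
\]
The band $\cB_n$ then spans $M$ octaves, while $\Lambda^\epsilon\le2$. Every fixed power of $r$ is negligible compared with $R$. We assume $|k_0|\ge\Lambda\kappa$, and we measure the errors by
\[
J_{n,k}=I_{n,k}/|k|^2 .
\]
The vectors $J^\loc,J^\low,J^\tail$ are defined in the same way. The whole gain comes from the factor $M$ in the next lemma.

\begin{lem}\label{lem:var}
For $k\in\cA_{n-1}$ we have $v_{n,k}\ge cM|k|^4K_n^{-2\epsilon}$.
\end{lem}

\begin{proof}
Let $2K_n/R^2\le|p|\le K_n/(2R)$ and $q=k-p$. Then $p,q\in\cB_n$ and $|k|\le R^{-3}|p|$. We have $p\times q=p\times k$, and
\[
m(p)-m(q)=-(1+\epsilon)(k\cdot p)|p|^{-3-\epsilon}+O(|k|^2|p|^{-3-\epsilon}).
\]
If the angle between $p$ and $k$ lies in $[\pi/6,\pi/3]$, it follows that $|b(p,q)|\ge c|k|^2|p|^{-1-\epsilon}$. So each of $M-2$ dyadic annuli contributes at least $c|k|^4K_n^{-2\epsilon}$.
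\end{proof}

Together with \eqref{Fnorm}, this gives
\begin{equation}\label{FJ}
\norm{F_n}_r\le CrM^{-1/2}K_n^\epsilon\norm{J_{n-1}}_r .
\end{equation}

Since $r$ is of order $M$, hypercontractivity would lose more on $S^\loc$ than Lemma~\ref{lem:var} gains. We avoid that loss by showing that $|J^\loc|$ is concentrated. Note that $b(p,q)=0$ when $|p|=|q|$. Hence $S^\loc=\sum_p|p|^2a_p^*J_p^\loc$ with
\begin{equation}\label{Jloc}
J^\loc_p=\frac2{|p|^2}\sum_{q:\ (p,q)\in\cT^n,\ |q|<|p|}b(p,q)\,a_q^*a_{p+q}F_n .
\end{equation}

\begin{lem}\label{lem:loc}
If $M$ is large, then $\|J^\loc\|_r\le CM^{-1/2}\norm{J_{n-1}}_r$.
\end{lem}

\begin{proof}
We condition on $\cF_{n-1}$, and write $J=J_{n-1}$. By \eqref{Fn},
\[
J_p^\loc=\sum_{q,q'}\Theta(p,q,q')\,\xi_q\xi_{q'},\qquad
\Theta(p,q,q')=4\,\frac{b(p,q)}{|p|^2}\,b(p+q,q')\,\frac{|k|^2J_k}{v_{n,k}},
\]
where $k=p+q+q'$. The indices are restricted by $k\in\cA_{n-1}$, $p+q\in\cB_n$, $q'\in\cB_n$ and $K_{n-1}<|q|<|p|\le K_n$. In particular $|p|\ge K_n/(2R^2)$. So $q+q'=k-p\ne0$, and $J_p^\loc$ lies in the second chaos of the modes above $K_{n-1}$.

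For $\ell\in\cB_n$, Lemma~\ref{lem:coef}(a) gives
\[
\sum_{p+q=\ell,\ K_{n-1}<|q|<|p|}\frac{b(p,q)^2}{|p|^4}\le C|\ell|^4\sum_q\frac{|q|^{-2\epsilon}}{\max(|\ell|,|q|)^{6}}\le CK_n^{-2\epsilon}.
\]
Summing next over $\ell+q'=k$, and using Lemma~\ref{lem:var}, we find
\begin{equation}\label{HS}
\norm{\Theta}_{\ell^2}^2\le CK_n^{-2\epsilon}\sum_k\frac{|k|^4|J_k|^2}{v_{n,k}}\le\frac CM|J|^2 .
\end{equation}
The same two lemmas and $\Lambda^\epsilon\le2$ give the pointwise bound
\[
|\Theta(p,q,q')|\le CR^4K_n^{-2}\,|J_{p+q+q'}| .
\]
Symmetrise $\Theta$ in $(q,q')$, which preserves both bounds. Regard it as a matrix whose rows are labelled by one of the three indices, and whose columns by the other two. The absolute row sums are at most $CR^4\norm{J}_{\ell^1}$, and the absolute column sums at most $CR^4K_n^{-2}\norm{J}_{\ell^1}$. Since $\norm{J}_{\ell^1}\le CK_{n-1}|J|$, Schur's test shows that each such matrix $\mathsf T$ satisfies
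\begin{equation}\label{op}
\norm{\mathsf T}_{\mathrm{op}}\le CR^4\Lambda^{-1}|J|=CR^{-1}|J| .
\end{equation}

Expand $|J^\loc|^2=\sum_p\overline{J_p^\loc}J_p^\loc$ by Wick's product formula. Its conditional mean is $2\norm{\Theta}_{\ell^2}^2$. The rest is a fourth chaos, obtained by contracting the index $p$, plus a second chaos, obtained by contracting $p$ and one of $q,q'$. Up to a constant, each of the two kernels is $\mathsf T^*\mathsf T$ or $\mathsf T\mathsf T^*$ for one of the matrices above. Its $\ell^2$ norm is therefore at most $C\norm{\mathsf T}_{\mathrm{op}}\norm{\Theta}_{\ell^2}$. By \eqref{HS}, \eqref{op} and hypercontractivity in degree $4$,
\[
\EE\big[|J^\loc|^r\,\big|\,\cF_{n-1}\big]^{2/r}\le C\big(M^{-1}+r^2R^{-1}\big)|J|^2 .
\]
For large $M$ we have $r^2R^{-1}\le M^{-1}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eigen}]
By \eqref{currents} and \eqref{low}, and because $J^\low$ is indexed by modes longer than $K_n/(2R^2)$,
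\begin{equation}\label{Jlow}
K_n^\epsilon\|J^\low\|_r\le Cr^{18}R^4\Lambda^{-1}\norm{F_n}_r=Cr^{18}R^{-1}\norm{F_n}_r .
\end{equation}

In $S^\tail$, group the triads acting on $F_i$ by the interval $(K_{j-1},K_j]$, $j\le i$, that contains the length of the parent. The parent is the shortest leg. Its length is at most
\[
\min(K_j,K_i/R)\le h:=K_iR^{-1}\Lambda^{-(i-j)/2}.
\]
By Lemma~\ref{lem:coef}(c), such a group has $\sigma\le C\sqrt r\,K_i^2R^{-2}\Lambda^{-(i-j)}K_{n-1}^{-\epsilon}$. We sum \eqref{multi} over $j$ and $i$, and use \eqref{currents}, to get
\begin{equation}\label{Jtail}
K_n^\epsilon\|J^\tail\|_r\le Cr^{10}R^{-2}\sum_{i<n}\Lambda^{-2(n-1-i)}\norm{F_i}_r .
\end{equation}

At the initial step, Lemma~\ref{lem:coef}(b) with $h=H=K_0$ and Lemma~\ref{lem:gauss} give $K_0^\epsilon\norm{J_0}_r\le D_0$, with $D_0\ge1$ depending only on $M$. Also $\norm{F_0}_r\le r$. We claim that for all $n$
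\[
K_n^\epsilon\norm{J_n}_r\le D_04^{-n},\qquad\norm{F_n}_r\le rD_04^{-n}.
\]
Assume this for all smaller indices. If $M$ is large, the second bound follows from \eqref{FJ} and $\Lambda^\epsilon\le2$. Then Lemma~\ref{lem:loc}, \eqref{Jlow} and \eqref{Jtail} give
\[
K_n^\epsilon\norm{J_n}_r\le C\big(M^{-1/2}+r^{19}R^{-1}\big)D_04^{-n}.
\]
We now fix $M$ so large that the factor in front of $D_04^{-n}$ is at most $1$, and that the earlier conditions on $M$ hold. This proves the claim.

Thus $F=\sum F_n$ converges in $L^r$. Let $G\in\cC$ be $\cF_{n-1}$-measurable, and put $F^{(n)}=F_0+\dots+F_n$. By \eqref{error} and \eqref{Szero},
\[
\EE[F^{(n)}\cL G]=\EE[F^{(n)}\cL_nG]=-\EE[G\,\cL_nF^{(n)}]=\lambda\,\EE[F^{(n)}G].
\]
Since $\cL G\in L^2$, letting $n\to\infty$ gives \eqref{eigen}. The degree bound is \eqref{degree} with $j=-1$, and the orthogonality was noted after \eqref{Fn}.
\end{proof}

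\subsection{From Eigenfunctions to Trajectories}\label{ssec:traj}

From here to the end of the section, constants may depend on $\epsilon$ and $\beta$, but not on $k_0$ or $\lambda$.

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which reads as follows. Let $(\nu_t)_{0\le t\le\tau}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Let $V$ be a Borel vector field whose components are integrable for $\nu_t\,dt$. Assume that $\frac d{dt}\int G\,d\nu_t=\int V\cdot\nabla G\,d\nu_t$ for all smooth cylinder functions $G$ that are bounded with bounded derivatives. Then the $\nu_t$ are the marginals of a probability measure on paths whose coordinates are absolutely continuous and solve $\dot x=V(x)$. By normalisation, the statement applies to finite measures of constant mass.

\begin{lem}\label{lem:super}
Let $g_t$, $0\le t\le\tau$, be real, with $|g_t|\le1$. Suppose that it solves \eqref{liouville} with a source such that $\int_0^\tau\norm{s_t}_1dt\le\alpha$. Then there are a Gibbsian solution on $[0,\tau]$ and a random variable $\zeta\in\{-1,0,1\}$ on the same space such that, as functions of $\omega_t$,
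\[
\norm{\EE[\zeta\,|\,\omega_t]-g_t}_1\le\alpha\qquad\text{for all }t .
\]
\end{lem}

\begin{proof}
Let $\rho=(1+g)/2$, and write its source as $s/2=s'-s''$, in positive and negative parts. We store the mass that is created or destroyed in an auxiliary real coordinate $y$:
\[
\nu_t=\rho_t\mu\otimes\delta_0+\int_t^\tau s'_\theta\,\mu\otimes\delta_{t-\theta}\,d\theta+\int_0^ts''_\theta\,\mu\otimes\delta_{t-\theta}\,d\theta .
\]
Differentiation shows that $\nu_t$ solves the continuity equation, without source, for the vector field equal to $(B,0)$ on $\{y=0\}$ and to $(0,1)$ elsewhere. Apply the superposition principle. Along the resulting paths $y$ is non-decreasing. Those with $y_0=y_\tau=0$ therefore solve $\dot\xi=B$, and the others have total mass at most $\alpha/2$.

Keeping only the former, we obtain a measure $\mathsf P^+$ on exact solutions. Its marginals satisfy $\mathsf P^+_t\le\rho_t\mu$, with missing mass at most $\alpha/2$. In the same way, $(1-g)/2$ yields a measure $\mathsf P^-$.

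The measures $\mu-\mathsf P_t^+-\mathsf P_t^-$ are non-negative, are bounded by $\mu$, and solve the continuity equation for $B$. So they are the marginals of a third measure $\mathsf P^0$ on exact solutions. The sum $\mathsf P^++\mathsf P^-+\mathsf P^0$ is the law of a Gibbsian solution. Let $\zeta$ be $1$, $-1$ and $0$ on the three components. Then $\EE[\zeta\,|\,\omega_t]\,\mu=\mathsf P_t^+-\mathsf P_t^-$, which proves the estimate.
\end{proof}

\begin{prop}\label{prop:real}
Let $k_0,\lambda,F$ be as in Proposition~\ref{prop:eigen}, and put $\Gamma=|k_0|^{2-\epsilon}$. Let $z(t)$ be a constant multiple of $e^{\lambda t}$ with $|z|\le1$ on $[0,\tau]$. For every $\delta\in(0,1)$ there are a Gibbsian solution on $[0,\tau]$ and a random variable $|\zeta|\le1$ such that
\[
\norm{\EE[\zeta\,|\,\omega_t]-\delta\re(z(t)F)}_2\le C\delta^{10}(1+\Gamma\tau)^{1/2},\qquad0\le t\le\tau .
\]
\end{prop}

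\begin{proof}
Put $f_n=\delta\re(z(t)F_n)$. By \eqref{eigen}, $f=\sum f_n$ solves the Liouville equation. Choose a smooth $\varphi$ with $|\varphi|\le2$, $0\le\varphi'\le1$, and $\varphi(x)=x$ on $[-1,1]$. Set
\[
e_n=f_n-2^{-n-2}\varphi(2^{n+2}f_n),\qquad g=f-\sum_{n\ge0}e_n .
\]
Then $|g|\le1$. The function $e_n$ and its derivatives vanish outside $\Omega_n=\{|f_n|>2^{-n-2}\}$. Markov's inequality and the choice of $r$ give
\[
\mu(\Omega_n)\le C\delta^r2^{-nr}=C\delta^r\Lambda^{-4n}.
\]
Since $r\ge40$, H\"older's inequality yields $\norm{g-f}_2\le\sum_n\norm{f_n}_4\,\mu(\Omega_n)^{1/4}\le C\delta^{10}$.

Each $e_n$ is a smooth function of finitely many modes, with polynomially bounded derivatives. It therefore solves \eqref{liouville} with source
\[
(\partial_t+\cL)e_n=\big(1-\varphi'(2^{n+2}f_n)\big)(\partial_t+\cL)f_n .
\]
By \eqref{total}, \eqref{galerkin} and the $L^2$ bound in the proof of Lemma~\ref{lem:gauss}(b),
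\[
\norm{(\partial_t+\cL)f_n}_2\le C\delta\,(n+1)^{3/2}\Lambda^{2n}\,\Gamma\,4^{-n}.
\]
The factor $\Lambda^{2n}$ is compensated by $\mu(\Omega_n)^{1/2}$. By the Cauchy--Schwarz inequality, $g$ solves \eqref{liouville} with a source such that $\norm{s_t}_1\le C\delta^{20}\Gamma$. Apply Lemma~\ref{lem:super}, and note that a function bounded by $2$ with $L^1$ norm at most $\alpha$ has $L^2$ norm at most $\sqrt{2\alpha}$.
\end{proof}

\subsection{Proof of Non-Uniqueness}\label{ssec:proof}

Every Gibbsian solution on $[0,\tau]$ has a \emph{stationary version} on $\R$. Since both endpoints have law $\mu$, we can concatenate copies of it on the intervals $[j\tau,(j+1)\tau]$, $j\in\Z$, conditionally independent given the endpoints. We then shift time by an independent variable, uniform on $[0,\tau]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Apply Proposition~\ref{prop:eigen} with $F_0=\xi_{k_0}$, along a sequence of large $k_0$ of increasing length. For $|k|\le|k_0|$, the eigenfunction satisfies $\EE[F\bar\xi_k]=1$ if $k=k_0$, and $\EE[F\bar\xi_k]=0$ otherwise. So these eigenfunctions are linearly independent.

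(2) Let $\delta$ be small and $L=\lceil\delta^{-3}\rceil$. Choose $k_0$ with $2\pi L\le\Gamma T\le8\pi L$. For $j=1,\dots,L$, apply Proposition~\ref{prop:real} on $[0,2T]$ with $F_0=\xi_{k_0}$, $\lambda=2\pi ij/T$ and $z=e^{\lambda t}$. The $j$-th solution satisfies
\[
\EE[\zeta\,\bar\xi_{t,k_0}]=\tfrac\delta2e^{2\pi ijt/T}+O(\delta^8).
\]
Put $X_j(t_0)=\frac1T\int_{t_0}^{t_0+T}e^{-2\pi ijt/T}\,\bar\xi_{t,k_0}\,dt$. For all $t_0\in[0,T]$ we get $|\EE[\zeta X_j(t_0)]|\ge\delta/3$, and so $\EE|X_j(t_0)|^2\ge\delta^2/9$. The stationary version of the $j$-th solution therefore has $\EE|X_j(0)|^2\ge\delta^2/18$.

For a stationary solution, all the numbers $\EE|X_j(0)|^2$ are determined by the correlation function of the mode $k_0$ on $[0,T]$. By Bessel's inequality their sum is at most $1$. If our $L$ stationary solutions had the same correlation function on $[0,T]$, we would get $L\delta^2/18\le1$. This is false for small $\delta$.

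(3) For integers $a\ge2$ and $1/\delta\ge2$, and for $|k_0|\ge D$, apply Proposition~\ref{prop:real} with
\[
F_0=\xi_{k_0},\qquad\lambda=\Gamma,\qquad\tau=a/\Gamma,\qquad z(t)=e^{\Gamma(t-\tau)}.
\]
Let $\mathsf P$ be a mixture, with positive weights, of the stationary versions of these countably many solutions. Fix $T>0$. Let $U$ be the set of data $\omega_0$ whose conditional law on $[0,T]$ under $\mathsf P$ is a Dirac mass, say at the path $\Phi(\omega_0)$. It is enough to show that $\mu(U)=0$, since $T$ can then range over the rationals.

Consider one solution of the family, with $\tau\le T$. By the construction of $\mathsf P$, for almost every $t_0\in[0,1/\Gamma]$ we have $\omega_\tau=\Phi_{\tau-t_0}(\omega_{t_0})$ almost surely on $\{\omega_{t_0}\in U\}$. Fix such a $t_0$. Let $\chi\in\cC$, with $0\le\chi\le1$, depend only on modes shorter than $k_0$, and put $\psi=\chi\sgn(\re\xi_{k_0})$. By the orthogonality in Proposition~\ref{prop:eigen},
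\[
\EE[\zeta\,\psi(\omega_\tau)]=\delta\,\pi^{-1/2}\,\EE[\chi]+O(\delta^{10}\sqrt a).
\]
On the other hand, $\psi(\omega_\tau)$ is a function of $\omega_{t_0}$ on $\{\omega_{t_0}\in U\}$. Hence
\begin{align*}
\EE[\zeta\,\psi(\omega_\tau)]&\le\norm{\EE[\zeta\,|\,\omega_{t_0}]}_1+\EE\big[\chi(\omega_\tau)1_{U^c}(\omega_{t_0})\big]\\
&\le C\delta e^{-a}+C\delta^{10}\sqrt a+\norm{\chi-1_U}_1+\tau\norm{\cL\chi}_1 .
\end{align*}
Let first $|k_0|\to\infty$, so that $\tau\to0$, and then $\chi\to1_U$ in $L^1$. We obtain $\mu(U)\le Ce^{-a}+C\delta^9\sqrt a$. Letting $\delta\to0$ and then $a\to\infty$ gives $\mu(U)=0$.

(4) For the solution in (3), there are a time $t_1>0$ and a real function $|\psi|\le\frac12$ such that $\zeta=\psi(\omega_{t_1})-\EE[\psi(\omega_{t_1})\,|\,\omega_0]$ is not zero. Define $\rho_t(\omega_t)=1+\EE[\zeta\,|\,\omega_t]$. Then $\EE[\rho_tG]=\EE[(1+\zeta)G(\omega_t)]$, so $\rho$ solves the Liouville equation. We have $0\le\rho_t\le2$ and $\rho_0=1$, while $\EE[(\rho_{t_1}-1)\psi]=\EE[\zeta^2]>0$.

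(5) Fix $k_0$, and apply Proposition~\ref{prop:real} with $F_0=|\xi_{k_0}|^2-1$, $\lambda=\Gamma$, $\tau=2/\Gamma$ and $z=e^{\Gamma t-2}$. Since $\EE[F\cE]=\EE[F_0\cE]=m(k_0)w_{k_0}$, we have
\[
\EE[\zeta\,\cE(\omega_t)]=\delta\,m(k_0)w_{k_0}\,e^{\Gamma t-2}+O(\delta^{10}).
\]
If $\delta$ is small, then for each $t\in[0,1/\Gamma]$ we have $\cE(\omega_{t+1/\Gamma})\ne\cE(\omega_t)$ with positive probability. The stationary version inherits this property.
\end{proof}

\section{The Case of an Anisotropic Kernel}\label{sec:aniso}

We now let $\epsilon$ be any number in $(0,1)$, and replace the symbol of $(-\Delta)^{-(1+\epsilon)/2}$ by
\begin{equation}\label{aniso}
m(k)=|k|^{-1-\epsilon}\big(1+\eta\cos(2N\theta_k)\big),
\end{equation}
where $\theta_k$ is the polar angle of $k$ and $N$ is an integer. The symbol is still positive, even, homogeneous and smooth away from the origin. The equation is thus again a Hamiltonian transport equation, and $\mu$, $\cE$, $b$ and $\cL$ are defined as before. The proof of \eqref{total} is unchanged, with a constant that now depends on $N$.

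\begin{thm}\label{thm:aniso}
Let $\epsilon\in(0,1)$, $\eta\in(0,\frac12)$ and $\beta>-1/(1+\eta)$. For all sufficiently large $N$, the five conclusions of Theorem~\ref{thm:main} hold for the symbol \eqref{aniso}.
\end{thm}

Sections~\ref{ssec:traj} and \ref{ssec:proof} use only \eqref{total}, \eqref{galerkin} and the conclusion of Proposition~\ref{prop:eigen}. So it suffices to prove the latter, and we run the scheme of Section~\ref{ssec:scheme} with $R=8$. Here $C$ and $c$ may depend on $\epsilon,\eta,\beta$, but not on $\Lambda$, $N$ or $k_0$. The oscillation of the symbol removes the cancellation in $m(p)-m(q)$, and this makes the high modes act more strongly.

\begin{lem}\label{lem:var2}
For every large $\Lambda$, if $N$ is large depending on $\Lambda$, and $|k_0|$ is large depending on $N$ and $\Lambda$, then $v_{n,k}\ge c|k|^2K_n^{2-2\epsilon}$ for all $n\ge1$ and $k\in\cA_{n-1}$.
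\end{lem}

\begin{proof}
Write $p=K_nx$ and $k=K_ny$, so that $\Lambda^{-2}\le|y|\le\Lambda^{-1}$. Let $\phi\not\equiv0$ be a smooth radial function with $0\le\phi\le1$, supported in $\frac1{32}\le|x|\le\frac1{16}$. On its support, $p$ and $k-p$ belong to $\cB_n$. So $v_{n,k}$ is at least $cK_n^{4-2\epsilon}$ times a Riemann sum, of mesh $1/K_n$, for
\[
\int\phi(x)\,(x\times y)^2\big(m(x)-m(x-y)\big)^2\,dx .
\]
Expand the square. The terms that do not depend on $N$ add up to at least $\frac12\eta^2|x|^{-2-2\epsilon}$, and contribute at least $c|y|^2$. The other terms oscillate, with phases equal to $2N$ or $4N$ times one of $\theta_x$, $\theta_{x-y}$, $\theta_x\pm\theta_{x-y}$. We have $\nabla\theta_x=x^\perp/|x|^2$, while $y\ne0$ and $x\ne y/2$. So the gradients of these four functions do not vanish on the compact set of admissible $(x,y)$. By integration by parts, the oscillating terms tend to zero as $N\to\infty$, uniformly in $y$. For fixed $N$, the Riemann sums converge uniformly in $y$ as $|k_0|\to\infty$.
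\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aniso}]
Let $|q|\le|p|$ and $k=p+q$. From $|p\times q|\le|k||q|$ we get, uniformly in $N$,
\[
|b(p,q)|\le C|k||q|^{-\epsilon}.
\]
Hence a set of triads with parents of length at most $h$ and children of length at most $H$ has $\sigma\le ChH^{1-\epsilon}$. If instead all legs have length at most $H$ and one child has length at most $h$, then $\sigma\le CHh^{1-\epsilon}$. So the bound of Lemma~\ref{lem:coef}(b) still holds, and with it \eqref{low}. From \eqref{multi}, grouping the triads of $S^\tail$ by the length of the parent as before, we also get
\[
\|S^\loc\|_r\le Cr^8K_n^{2-\epsilon}\norm{F_n}_r,\qquad
\|S^\tail\|_r\le Cr^8K_n^{1-\epsilon}\sum_{i<n}K_i\norm{F_i}_r .
\]
This time we define $I^\loc$ by Lemma~\ref{lem:gauss}(c), in the same way as $I^\low$, and we put $J_{n,k}=I_{n,k}/|k|$. By \eqref{currents},
\[
\norm{J_n}_r\le Cr^{18}K_n^{1-\epsilon}\Big(\norm{F_n}_r+\sum_{i<n}\Lambda^{-(n-1-i)}\norm{F_i}_r\Big),\qquad n\ge1 .
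\]
Lemma~\ref{lem:var2} and \eqref{Fnorm} give $\norm{F_{n+1}}_r\le CrK_{n+1}^{-(1-\epsilon)}\norm{J_n}_r$. Therefore
\[
\norm{F_{n+1}}_r\le Cr^{19}\Lambda^{-(1-\epsilon)}\Big(\norm{F_n}_r+\sum_{i<n}\Lambda^{-(n-1-i)}\norm{F_i}_r\Big),\qquad n\ge1 .
\]
At the initial step, $\norm{J_0}_r\le C_\Lambda K_0^{1-\epsilon}$. So $\norm{F_0}_r$ and $\norm{F_1}_r$ are bounded independently of $k_0$ and $\lambda$.

Since $r=4\log_2\Lambda$ and $\epsilon<1$, we can fix $\Lambda$ so that $Cr^{19}\Lambda^{-(1-\epsilon)}\le1/36$ and the condition in \eqref{low} holds. We then choose $N$, and the lower bound on $|k_0|$, by Lemma~\ref{lem:var2}. Induction gives $\norm{F_n}_r\le D4^{-n}$. The last paragraph of the proof of Proposition~\ref{prop:eigen} now applies without change.
\end{proof}

\section{Concluding Remarks: a Comparison with Euler Equations}\label{sec:remarks}

Both proofs stop short of $\epsilon=1$. In Section~\ref{sec:iso}, one step multiplies the error by about $\Lambda^\epsilon M^{-1/2}$, while $\Lambda$ must be exponentially large in $M$. This forces $\epsilon$ to be small, and we have not computed $\epsilon_0$. In Section~\ref{sec:aniso}, one step gains $\Lambda^{-(1-\epsilon)}$, which disappears exactly at the homogeneity of the Biot--Savart law. Note also that the perturbation in \eqref{aniso} is small in amplitude, but its angular derivatives are large. Uniqueness for the Euler equations, and for the isotropic equations with $\epsilon_0<\epsilon<1$, is not decided here.

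Finally, we return to point vortices. The limits of equilibrium vortex dynamics obtained in \cite{Fl,FS} are Gibbsian solutions. A uniqueness theorem for such solutions would have upgraded the static Central Limit Theorem to convergence of the whole process. Theorem~\ref{thm:main} shows that no such theorem holds across the family \eqref{eq}: for small $\epsilon$, the equation and the Gibbs measure do not even determine the time correlations. This does not exclude that the vortex systems select one solution among the many. If they do, the selection must use further information. Conservation of $\cE$ is a natural candidate, and by Theorem~\ref{thm:main}(5) it is a genuine restriction. We do not know whether it restores uniqueness.

\end{document}
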